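\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\cc}[1]{\mathcal{#1}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\begin{document}
\title{Approximating path-width and directed path-width\\ within a polylogarithm of the optimum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The tree-width of a graph can be approximated in polynomial time within a factor polylogarithmic in the tree-width itself. For path-width, the ratios in the literature either grow with the size of the graph or are at least linear in the tree-width. We give a polynomial-time algorithm which finds, in a graph of path-width $k$, a path-decomposition of width $O(k\log^3 k)$. This follows from a theorem on digraphs: in an $n$-vertex digraph of directed path-width $k$ we find a directed path-decomposition of width $O(k\log^2 k\,\log(k+\log n))$. The same method gives the same bounds for tree-depth and cycle rank respectively.
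\end{abstract}

\section{Introduction}
A \emph{path-decomposition} of a graph $G$ is a sequence $(V_1,\ldots,V_m)$ of sets of vertices, called \emph{bags}, such that:
\begin{itemize}
\item the bags containing any given vertex form a non-empty interval of the sequence;
\item both ends of every edge lie in a common bag.
\end{itemize}
Its \emph{width} is $\max_i|V_i|-1$, and the \emph{path-width} of $G$ is the least width of a path-decomposition. Arranging the bags in a tree instead gives the \emph{tree-width}. Both parameters are NP-hard to compute, and under the Small Set Expansion Conjecture neither can be approximated within a constant factor \cite{WAPL}. They are mostly of use when they are much smaller than the number $n$ of vertices, and so one wants an approximation ratio which grows slowly with the optimum and does not depend on $n$. For tree-width this is known.

\begin{theorem}[Feige, Hajiaghayi and Lee \cite{FHL}]\label{t:FHL}
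Given a graph of tree-width $t\geq 2$, one can find in polynomial time a tree-decomposition of width $O(t\sqrt{\log t})$.
\end{theorem}

The usual way to build a path-decomposition is to remove a balanced separator and recurse \cite{BGHK}. This loses a further factor $\log n$ and gives the ratio $O(\log^{3/2}n)$ of \cite{FHL}, which Bansal, Katzelnick and Schwartz \cite{BKS} improved to $\log^{1+o(1)}n$. A ratio independent of $n$ was obtained by quite different means.

\begin{theorem}[Groenland, Joret, Nadara and Walczak \cite{GJNW}]\label{t:GJNW}
Given a graph of tree-width $t\geq 2$ and path-width $k$, one can find in polynomial time a path-decomposition of width $O(kt\sqrt{\log t})$.
\end{theorem}

As $t$ may be as large as $k$, the ratio here is superlinear in $k$ in the worst case.

A \emph{directed path-decomposition} of a digraph $D$ is defined by replacing the second condition above with the following one (see Bar\'at \cite{B}):
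\begin{itemize}
\item for every edge $(x,y)$ there are $i\leq j$ with $x\in V_i$ and $y\in V_j$.
\end{itemize}
The least width of such a decomposition is the \emph{directed path-width} of $D$. Replacing each edge of a graph by two opposite edges turns path-width into directed path-width. Erde \cite{E} showed that directed separations can be uncrossed much as in graphs, and deduced an exact duality between directed path-width and \emph{diblockages}. A diblockage of order $k$ orients all the separations of order less than $k$, and so may have size $n^{\Omega(k)}$. Similarly, the exact algorithm of Tamaki \cite{T} takes time $n^{O(k)}$. In polynomial time, Kintali, Kothari and Kumar \cite{KKK} obtained the ratio $O(\log^{3/2}n)$.

Our main result decides between the two sides of this duality in polynomial time, up to a much smaller factor.

\begin{theorem}\label{t:main}
There is a deterministic polynomial-time algorithm which, given an $n$-vertex digraph of directed path-width $k\geq 2$, finds a directed path-decomposition of width
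\[
O\big(k\log^2k\,\log(k+\log n)\big).
\]
\end{theorem}

For graphs the dependence on $n$ can be removed. This gives an analogue of Theorem \ref{t:FHL} for path-width, with a ratio which, as a function of $k$, is exponentially smaller than that of Theorem \ref{t:GJNW}.

\begin{theorem}\label{t:graphs}
There is a deterministic polynomial-time algorithm which, given a graph of path-width $k\geq2$, finds a path-decomposition of width $O(k\log^3k)$.
\end{theorem}

The method also applies to the tree-depth of graphs and to its directed analogue, cycle rank. For tree-depth, Czerwi\'nski, Nadara and Pilipczuk \cite{CNP} gave the ratio $O(t\log^{3/2}t)$, where $t$ is the tree-width. For cycle rank, Gruber \cite{G} gave the ratio $O(\log^{3/2}n)$; see \cite{HKLW} for recent work on this parameter.

\begin{theorem}\label{t:depth}
There are deterministic polynomial-time algorithms which find an elimination forest of height $O(k\log^3k)$ in a graph of tree-depth $k\geq2$, and one of height $O(k\log^2k\log(k+\log n))$ in an $n$-vertex digraph of cycle rank $k\geq 2$.
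\end{theorem}

The idea is to halve the width rather than the number of vertices. We look for disjoint parts of the digraph, each of which needs at least half of the available width. Outside these parts only half of the width is then left for arranging them in a line. Arranging the parts and decomposing what lies between them are thus two problems of half the width, and the recursion has depth $\log k$. That disjoint wide parts force extra width is also the principle behind Theorem \ref{t:GJNW}, where it is used to gain one unit at a time.

The difficulty is that the parts may be threaded on a large family of disjoint paths. Both problems would then pay for these paths, and so would all their subproblems. We call such a configuration a \emph{pipe}, and show that pipes can be recognised and dealt with directly.

The paper is structured as follows. In Section \ref{s:lay} we introduce the more general problem which is solved by the recursion. In Section \ref{s:pipes} we deal with pipes, and in Section \ref{s:sep} we find the separators that we need. In Section \ref{s:rec} we prove Theorems \ref{t:main} and \ref{t:graphs}, and in Section \ref{s:depth} we prove Theorem \ref{t:depth}.

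\section{Layouts and terminals}\label{s:lay}
Digraphs are loopless, paths are directed, `disjoint' means vertex-disjoint, and $\log$ is to base $2$. A non-empty set of vertices is \emph{strong} if it induces a strongly connected subdigraph. A \emph{component} is always a strong component, viewed as a set of vertices.

Given a directed path-decomposition and a bag $B$, a vertex outside $B$ is \emph{left} or \emph{right} of $B$ according to whether it occurs in earlier or later bags. A set is left or right of $B$ if all its vertices are. No edge goes from the right of $B$ to the left, and hence:
\begin{equation}\label{e:cross}
\text{every path from a vertex not left of $B$ to a vertex not right of $B$ meets $B$.}
\end{equation}
In particular, a strong set which misses $B$ is left or right of $B$, and the bags meeting a strong set form an interval.

\subsection{Layouts}
A \emph{layout} of a set $X\subseteq V(D)$ is a directed path-decomposition of $D$ in which each vertex outside $X$ occurs in exactly one bag. Its \emph{cost} is the largest number of vertices of $X$ in a bag. So a layout of $V(D)$ of cost $w$ is a directed path-decomposition of width $w-1$. By deleting bags contained in a neighbouring bag, we can store every layout with $O(n)$ bags.

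A \emph{guard} of a set $K$ is a set $Z$ which meets every strong set that meets both $K$ and $V(D)\setminus K$. We allow $Z$ to meet $K$.

\begin{lemma}\label{l:lay}
Every set $X$ has a layout of cost $|X|$. Moreover, given a layout of $X$ of cost $w$, the following hold, and the layouts in them can be found in polynomial time.
\begin{enumerate}
\item[(i)] For every $U\subseteq V(D)$, the set $X\cap U$ has a layout in $D[U]$ of cost at most $w$.
\item[(ii)] Every component of $D-X$ has a guard of size at most $w$.
\item[(iii)] If for each component $K$ of $D-X$ we are given a set $X_K\subseteq K$ with a layout in $D[K]$ of cost at most $w'$, then $X\cup\bigcup_KX_K$ has a layout of cost at most $w+w'$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first assertion use a single bag, and for (i) intersect the bags with $U$.

The index of the bag cannot decrease along an edge of $D-X$, so each component of $D-X$ lies in one bag. We split bags, listing their components in topological order. We may then assume that each component $K$ lies in a bag $K\cup Z$ with $Z\subseteq X$ and $|Z|\leq w$.

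An edge leaving $K$ ends in $Z$ or right of this bag, and an edge entering $K$ starts in $Z$ or left of it. By (\ref{e:cross}), a walk which leaves $K$ and returns to it must meet $Z$. This proves (ii). For (iii), replace the bag $K\cup Z$ by the bags of the layout of $X_K$, adding $Z$ to each of them.
\end{proof}

As in \cite{E}, a \emph{separation} is a pair $(A,B)$ with $A\cup B=V(D)$ and no edge from $B\setminus A$ to $A\setminus B$. Its \emph{order} is $|A\cap B|$. The \emph{meet} $(A\cap A',B\cup B')$ and \emph{join} $(A\cup A',B\cap B')$ of two separations are separations, and their orders have the same sum as the orders of the original two.

\begin{lemma}\label{l:chain}
Let $r_1,\ldots,r_m$ be distinct vertices and let $I\subseteq[m-1]$. Suppose that for each $i\in I$ there are at most $w$ disjoint paths from $\{r_j:j>i\}$ to $\{r_j:j\leq i\}$. Then one can find in polynomial time a set $X$, with a layout of cost at most $2w$, such that no component of $D-X$ contains vertices $r_a$ and $r_b$ with $a\leq i<b$ for some $i\in I$.
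\end{lemma}
\begin{proof}
For $i\in I$ consider the separations $(A,B)$ with $r_1,\ldots,r_i\in A$ and $r_{i+1},\ldots,r_m\in B$. By Menger's theorem their minimum order is at most $w$. Those of minimum order are closed under meets. Let $(A_i,B_i)$ be the meet of all of them, which can be found by a flow computation.

If $i<j$, then the meet of $(A_i,B_i)$ and $(A_j,B_j)$ is a candidate for $i$ and their join is a candidate for $j$. So both have minimum order, and it follows that $A_i\subseteq A_j$ and $B_i\supseteq B_j$. Write $I=\{i_1<\cdots<i_p\}$ and $X=\bigcup_{i\in I}(A_i\cap B_i)$. Then
\[
A_{i_1},\ A_{i_2}\cap B_{i_1},\ \ldots,\ A_{i_p}\cap B_{i_{p-1}},\ B_{i_p}
\]
is a layout of $X$, in which each vertex of $X$ in a bag belongs to one of the two adjacent separators $A_i\cap B_i$. No component of $D-X$ meets both $A_i$ and $B_i$. If $I=\emptyset$, take $X=\emptyset$.
\end{proof}

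\subsection{Terminals}
A \emph{family of terminals} is a family $\cc P$ of pairwise disjoint strong sets. We write $\cc P[U]$ for the family of terminals contained in $U$. A set \emph{hits} $\cc P$ if it meets every terminal. The family is \emph{$\theta$-guarded} if every terminal has a guard of size at most $\theta$.

Given an integer $c\geq0$, we call $(D,\cc P)$ \emph{$c$-feasible} if $D$ has a directed path-decomposition in which each terminal $P$ has a designated bag $B_P$ with
\[
B_P\cap P\neq\emptyset\qquad\text{and}\qquad|B_P\setminus P|\leq c.
\]
Thus a terminal does not pay for its own vertices, and the other bags may have any size. Note that $B_P$ meets at most $c$ terminals other than $P$. Being $c$-feasible and being $\theta$-guarded are both preserved on passing to a subfamily, or to an induced subdigraph containing all the terminals.

If $D$ has directed path-width $k$, then the family of all single vertices is $k$-feasible and $1$-guarded, and only $V(D)$ hits it. So it will be enough to find a cheap layout of a set hitting a feasible family. The reason for this generality is that feasibility is additive, with no loss.

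\begin{lemma}\label{l:add}
Let $c=c_1+c_2+1$ and let $(D,\cc P)$ be $c$-feasible. Let $\cc Q$ be a family of disjoint strong sets such that $(D[Q],\cc P[Q])$ is not $c_1$-feasible for any $Q\in\cc Q$. Then $(D,\cc Q)$ is $c_2$-feasible.
\end{lemma}
\begin{proof}
Take a decomposition witnessing that $(D,\cc P)$ is $c$-feasible, and let $Q\in\cc Q$. Its restriction to $Q$ does not witness $c_1$-feasibility, so some $P\in\cc P[Q]$ has $|(B_P\cap Q)\setminus P|\geq c_1+1$. Then $B_P$ meets $Q$ and $|B_P\setminus Q|\leq c_2$.
\end{proof}

\section{Pipes}\label{s:pipes}
We first show that a guarded family is easy to hit once we know roughly the order of its designated bags. We cannot simply follow this order, as very many disjoint paths may run backwards through a terminal. However, where this happens the guards prevent many paths from running forwards, and we can traverse that stretch in reverse.

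\begin{lemma}\label{l:order}
Let $(D,\cc F)$ be $c$-feasible and $\theta$-guarded. List $\cc F$ as $R_1,\ldots,R_m$ in the order of the designated bags, breaking ties arbitrarily, and let $r_i\in R_i$. Suppose we are given a permutation $r'_1,\ldots,r'_m$ of these vertices such that
\[
\big|\{r'_1,\ldots,r'_i\}\,\triangle\,\{r_1,\ldots,r_i\}\big|\leq e\qquad\text{for all }i,
\]
and the number $t=\theta+c+e+1$. Then one can find in polynomial time a set hitting $\cc F$ with a layout of cost at most $29t$.
\end{lemma}
\begin{proof}
Write $B_i$ for the designated bag of $R_i$. Call $i\in[m-1]$ \emph{narrow} if there are at most $8t$ disjoint paths from $\{r'_j:j>i\}$ to $\{r'_j:j\leq i\}$. The narrow indices cut $[m]$ into intervals, which we call \emph{sections}. Within a section only the last index can be narrow.

By Lemma \ref{l:chain} we find a set, with a layout of cost at most $16t$, after whose deletion each component contains vertices $r'_j$ from at most one section. Fix a section $J$.

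\begin{claim}\label{c:back}
If $a,b\in J$ and $a<b\leq a+t$, then there are at least $t$ disjoint paths from $R_b$ to $R_a$.
\end{claim}
\begin{proof}[Proof of claim]
Since $a$ is not narrow, there are more than $8t-e$ disjoint paths from $\{r_j:j>a\}$ to $\{r_j:j\leq a\}$. We discard:
\begin{itemize}
\item those starting at some $r_j$ with $j\leq b$, of which there are at most $t$;
\item those with an end in a terminal meeting $B_a$ or $B_b$, of which there are at most $2c+2$;
\item those meeting $B_a\setminus R_a$ or $B_b\setminus R_b$, of which there are at most $2c$.
\end{itemize}
More than $t$ paths remain. Each starts right of $B_b$ and ends left of $B_a$. By (\ref{e:cross}) it meets $B_b$ and afterwards $B_a$, and it does so in $R_b$ and $R_a$ respectively.
\end{proof}

\begin{claim}\label{c:forward}
For each $i\in J$ there are at most $6t$ disjoint paths from $\{r'_j:j\in J,\,j\leq i\}$ to $\{r'_j:j\in J,\,j>i\}$.
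\end{claim}
\begin{proof}[Proof of claim]
Let $S$ be the union of $B_i\setminus R_i$ and a guard of $R_i$ of size at most $\theta$, so that $|S|<t$. Call $j$ \emph{intact} if $R_j\cap S=\emptyset$. Fewer than $t$ indices are not intact, so consecutive intact indices in $J$ differ by at most $t$. By Claim \ref{c:back}, and since terminals are strong, $D-S$ contains a path from $R_b$ to $R_a$ whenever $a<b$ are intact indices in $J$.

Suppose that $a<i<b$ with $a,b\in J$ intact, and that $D-S$ also contains a path from $R_a$ to $R_b$. Then $R_a$ and $R_b$ lie in one component of $D-S$. As $R_a$ is left of $B_i$ and $R_b$ is right of it, this component meets $B_i$, necessarily in $R_i$. It is not contained in $R_i$, and so it meets the guard of $R_i$, a contradiction.

Hence every path from $\{r_j:j\in J,\,j\leq i\}$ to $\{r_j:j\in J,\,j>i\}$ meets $S$, has an end $r_j$ with $j$ not intact, or starts at $r_i$. So at most $2t$ such paths are disjoint. Each of these two sets differs from its primed version in at most $2e$ vertices, and $2t+4e\leq6t$.
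\end{proof}

By Claim \ref{c:forward} we may apply Lemma \ref{l:chain} to the vertices $r'_j$ with $j\in J$, taken in reverse order, with every index in $I$. This gives a set with a layout of cost at most $12t$ which leaves at most one of these vertices in each component. We restrict it to the components belonging to $J$, and finally add the remaining vertices $r'_j$ at cost $1$. By Lemma \ref{l:lay} the total cost is at most $28t+1$.
\end{proof}

Next we show that this is the only obstacle to finding small balanced separators. Given a non-empty set $A\subseteq V(D)$, let us call a set \emph{heavy} if it contains more than half of $A$. We write
\[
\pi(c,\theta)=29(\theta+31c+7).
\]

\begin{lemma}\label{l:pipes}
Given $D$, $c$, $\theta$ and a $\theta$-guarded family $\cc P$, one can compute in polynomial time a list of subfamilies of $\cc P$, called \emph{pipes}, and for each pipe a set hitting it with a layout of cost at most $\pi(c,\theta)$. If $(D,\cc P)$ is $c$-feasible, then the list has the following properties.
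\begin{enumerate}
\item[(i)] For every non-empty $A\subseteq V(D)$ there are a pipe $\cc F$ and a set $S$ with $|S|\leq10c+2$ such that no heavy component of $D-S$ contains a terminal outside $\cc F$.
\item[(ii)] If $c=0$ and $D$ is strongly connected, then some pipe contains all but at most two terminals.
\end{enumerate}
\end{lemma}
\begin{proof}
We start the list with the empty family. Consider each ordered pair of distinct terminals $(P,Q)$ for which there are $2c+1$ disjoint paths from $Q$ to $P$, and fix $2c+1$ such paths. Let $\cc F(P,Q)$ consist of the terminals $R\neq P,Q$ such that $D-R$ has at most $c$ disjoint paths from $Q$ to $P$.

Define a tournament on $\cc F(P,Q)$ in which $R$ \emph{beats} $R'$ if at least $c+1$ of the fixed paths meet $R$ without having met $R'$ earlier. Pairs not decided by this rule are decided arbitrarily. Sort $\cc F(P,Q)$ by increasing number of wins, choose a vertex in each terminal, and run the procedure of Lemma \ref{l:order} with $e=30c+6$. If it produces a hitting set with a layout of cost at most $\pi(c,\theta)$, add $\cc F(P,Q)$ to the list.

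Now fix a decomposition witnessing that $(D,\cc P)$ is $c$-feasible, and let $A$ be given. We may assume that $D-S$ has a heavy component $\beta(S)$ whenever $|S|\leq8c$, since otherwise (i) holds with the empty pipe. This component is unique, and it shrinks as $S$ grows.

Call a terminal $R$ \emph{early} if $\beta(S)$ is right of $B_R$ for some $S$ with $|S|\leq4c$. Call it \emph{late} if $\beta(S)$ is left of $B_R$ for some such $S$. Let $B^-$ be the last designated bag of an early terminal, and let $S^-$ be a set witnessing this. Likewise let $B^+$ be the first designated bag of a late terminal, with witness $S^+$. If there is no early or no late terminal, we take the corresponding witness to be empty and omit the corresponding restriction below.

Let $\cc C$ be the family of terminals whose designated bags lie strictly between $B^-$ and $B^+$. The set $\beta(S^-\cup S^+)$ is right of $B^-$ and left of $B^+$, so every terminal contained in it belongs to $\cc C$. No member of $\cc C$ is early or late, and so
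\begin{equation}\label{e:central}
\beta(S)\cap B_R\neq\emptyset\qquad\text{whenever }R\in\cc C\text{ and }|S|\leq4c.
\end{equation}

We may assume $\cc C\neq\emptyset$. Choose $P\in\cc C$ so that the last bag meeting $P$ is as early as possible, and $Q\in\cc C$ so that the first bag meeting $Q$ is as late as possible. Call $R\in\cc C$ \emph{regular} if $P$ is left of $B_R$ and $Q$ is right of $B_R$.

Consider the terminals $R\in\cc C$ for which $P$ is not left of $B_R$. By the choice of $P$, they all meet the latest of their designated bags, so there are at most $c+1$ of them. The same holds for $Q$. Thus at most $2c+2$ members of $\cc C$ are irregular, and these include $P$ and $Q$.

Let $S$ consist of $S^-\cup S^+$ and one vertex from each irregular member of $\cc C$. Then $|S|\leq10c+2$, and every terminal contained in a heavy component of $D-S$ is regular. So for (i) it remains to find a pipe containing all regular terminals. We may assume that there is a regular terminal, so that $B_P$ comes before $B_Q$.

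\begin{claim}\label{c:flow}
The family $\cc F(P,Q)$ is defined. It contains all regular terminals, and at most $4c$ others.
\end{claim}
\begin{proof}[Proof of claim]
Let $U$ be the union of the bags from $B_P$ to $B_Q$. We first show that $D[U]$ contains $2c+1$ disjoint paths from $Q$ to $P$. Otherwise some set $T$ of size at most $2c$ meets all such paths. By (\ref{e:central}), the component
\[
\beta\big(T\cup(B_P\setminus P)\cup(B_Q\setminus Q)\big)
\]
meets both $B_P$ and $B_Q$. A shortest path in it from $B_Q$ to $B_P$ lies in $U$, by (\ref{e:cross}). It starts in $Q$, ends in $P$ and avoids $T$, a contradiction. So $\cc F(P,Q)$ is defined.

If $R$ is regular, then every path from $Q$ to $P$ meets $B_R$, and so $R\in\cc F(P,Q)$. Conversely, every $R\in\cc F(P,Q)$ meets $U$, since otherwise it would miss the $2c+1$ paths just found. Hence $R\in\cc C$, or $R$ meets $B_P$ or $B_Q$. Other than $P$ and $Q$, at most $2c$ members of $\cc C$ are irregular, and at most $2c$ terminals meet $B_P\cup B_Q$.
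\end{proof}

List $\cc F(P,Q)$ as $R_1,\ldots,R_m$ in the order of the designated bags, and fix $i$. Let $\cc L$ and $\cc R$ be the families of regular terminals which are left and right of $B_{R_i}$ respectively. By Claim \ref{c:flow}, at most $x=5c+1$ members of $\cc F(P,Q)$ belong to neither. In particular
\[
\cc L\subseteq\{R_1,\ldots,R_i\}\qquad\text{and}\qquad i\leq|\cc L|+x.
\]

Every $R\in\cc R$ beats every $R'\in\cc L$. Indeed, $R'$ is left of $B_R$ and $Q$ is right of $B_R$, so each fixed path meets $B_R$ before it can meet $R'$. For all but $c$ of the paths, the first vertex in $B_R$ belongs to $R$.

Consequently each member of $\cc L$ has fewer than $|\cc L|+x$ wins. Each member of $\cc R$ has at least this many, unless it beats fewer than $x$ members of $\cc R$. Counting the games among these exceptions shows that there are fewer than $2x$ of them. So in the sorted order at most $3x$ terminals outside $\cc L$ precede the last member of $\cc L$.

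It follows that the first $i$ terminals in the sorted order include at least $\min\{|\cc L|,i-3x\}\geq i-3x$ members of $\cc L$. Their symmetric difference with $\{R_1,\ldots,R_i\}$ therefore has size at most $6x=e$. Thus Lemma \ref{l:order} applies with $t=\theta+31c+7$, and $\cc F(P,Q)$ is on the list. This proves (i).

For (ii), take $A=V(D)$. Then $\beta(\emptyset)=V(D)$, so no terminal is early or late and $\cc C=\cc P$. At most two terminals are irregular, and the others lie in a pipe.
\end{proof}

\section{Separators}\label{s:sep}
We now find the separators of Lemma \ref{l:pipes} approximately. The rounding is the region growing of Leighton and Rao \cite{LR}. As in Seymour's work on packing directed circuits \cite{S}, the loss is logarithmic in the value of the linear program rather than in $n$.

For given $c$ and $\theta$, call a set $K$ \emph{easy} if we have found a subset of $K$ hitting $\cc P[K]$, together with a layout of it in $D[K]$ of cost at most $\pi(c,\theta)$. By Lemma \ref{l:lay}(i), subsets of easy sets are easy, and $K$ is easy whenever $\cc P[K]$ is contained in a pipe.

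\begin{lemma}\label{l:sep}
There is an integer $s=s(c)=O((c+1)\log(2c+2))$ with the following property. Given $D$, $c$, $\theta$, a $\theta$-guarded family $\cc P$ and a non-empty set $A\subseteq V(D)$, one can in polynomial time either
\begin{itemize}
\item correctly report that $(D,\cc P)$ is not $c$-feasible; or
\item find a set $S$ with $|S|\leq s$ such that every component of $D-S$ is easy or contains at most $\frac78|A|$ vertices of $A$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $\sigma=10c+2$ and choose a vertex $r_P$ in each terminal $P$. Given weights $x:V(D)\to\mathbb R_{\geq0}$, let $d(u,v)$ be the least total weight of the vertices of a path from $u$ to $v$, or $\infty$ if there is none. For each pipe $\cc F$ we minimise $x(V(D))$ subject to
\[
x(P)+\frac1{|A|}\sum_{a\in A}\min\{1,\,d(r_P,a)+d(a,r_P)\}\geq\frac12\qquad\text{for all }P\in\cc P\setminus\cc F.
\]
With auxiliary variables for the distances, this is a linear program of polynomial size. For the pipe in Lemma \ref{l:pipes}(i), the indicator function of the set given there is a solution. So if every optimum exceeds $\sigma$, we report that $(D,\cc P)$ is not $c$-feasible. Otherwise fix $\cc F$ and a solution $x$ of value at most $\sigma$.

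First put into $S$ one vertex of each terminal $P\notin\cc F$ with $x(P)\geq\frac1{10}$. There are at most $10\sigma$ of these. For any other $P\notin\cc F$, at least a quarter of the vertices $a\in A$ satisfy $d(r_P,a)+d(a,r_P)\geq\frac15$. Hence either $d(r_P,a)\geq\frac1{10}$ for at least an eighth of $A$, or $d(a,r_P)\geq\frac1{10}$ for at least an eighth of $A$.

Let $U=V(D)\setminus S$. While $U$ contains a terminal $P\notin\cc F$, do the following. We describe the first of the two cases above; in the second, all edges are reversed. Let $\delta(v)$ be the distance from $r_P$ to $v$ in $D[U]$, and for $0\leq\rho<\frac1{10}$ let
\[
I_\rho=\{v\in U:\delta(v)\leq\rho\},\qquad\partial_\rho=\{v\in U:\delta(v)-x(v)\leq\rho<\delta(v)\}.
\]
Then $I_\rho$ contains at most $\frac78|A|$ vertices of $A$. Also $I_\rho\cup\partial_\rho$ contains $r_P$ and all out-neighbours of $I_\rho$ in $U$. We claim that for some $\rho$,
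\begin{equation}\label{e:grow}
|\partial_\rho|\leq20\ln(20\sigma)\,x(I_\rho\cup\partial_\rho).
\end{equation}

Suppose not, and let $g(\rho)=\int_0^\rho|\partial_y|\,dy$, so that $g(\rho)\leq x(I_\rho\cup\partial_\rho)\leq\sigma$. No $\partial_\rho$ is empty, and hence $g(\frac1{20})\geq\frac1{20}$. Moreover $g'>20\ln(20\sigma)\,g$ almost everywhere. Together these give $g(\frac1{10})>\sigma$, a contradiction.

Only $O(n)$ values of $\rho$ need to be tried. We choose one satisfying (\ref{e:grow}), add $\partial_\rho$ to $S$, and remove $I_\rho\cup\partial_\rho$ from $U$.

The removed sets are disjoint, so at the end $|S|\leq10\sigma+20\sigma\ln(20\sigma)$. Each component of $D-S$ lies in one of the sets $I_\rho$ or in the final set $U$. In the latter case all the terminals it contains belong to $\cc F$, and so it is easy.
\end{proof}

\section{Halving the width}\label{s:rec}
Fix integers $n\geq2$ and $k\leq n$, and write
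\[
\Lambda=\log(k+2+\log n),\qquad F(c)=\alpha\,(c+1)\log^2(2c+2)\,\Lambda,
\]
where $\alpha$ is a sufficiently large absolute constant. These quantities are used only in the analysis. It is important in the following statement that the coefficient of $\theta$ does not depend on $c$.

\begin{theorem}\label{t:rec}
There is a polynomial-time algorithm which takes a digraph $D$ with at most $n$ vertices, integers $0\leq c\leq k$ and $\theta\geq0$, and a $\theta$-guarded family $\cc P$, and either
\begin{itemize}
\item correctly reports that $(D,\cc P)$ is not $c$-feasible; or
\item finds a set hitting $\cc P$ with a layout of cost at most $F(c)+29\theta$.
\end{itemize}
\end{theorem}
\begin{proof}
We use induction on $c$, and may assume that $\cc P\neq\emptyset$.

If $c=0$, we treat each component of $D$ separately. If no pipe is as in Lemma \ref{l:pipes}(ii), we report infeasibility. Otherwise we take one vertex from each of the at most two missing terminals and then use the layout of the pipe. The cost is at most $2+\pi(0,\theta)\leq F(0)+29\theta$.

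So let $c\geq1$ and $s=s(c)$, and write $c=c_1+c_2+1$ with $c_1=\lfloor(c-1)/2\rfloor$. We will apply Lemma \ref{l:sep} with parameter $c$, to subfamilies of $\cc P$ in induced subdigraphs of $D$. If any of these applications reports infeasibility, then $(D,\cc P)$ is not $c$-feasible and we stop.

\medskip\noindent\emph{Step 1: finding the wide parts.}
We construct a forest of strong sets, called \emph{pieces}, whose roots are the components of $D$. Each piece which is not known to be easy comes with a guard in $D$ of size at most $16s$. For the roots this guard is empty.

A piece $K$ is \emph{good} if it is known to be easy or contains no terminal. Otherwise we run the algorithm on $(D[K],\cc P[K])$ with parameters $c_1$ and $\theta$. If this returns a layout then $K$ is also good, and if it reports infeasibility then $K$ is \emph{bad}. Good pieces have no children.

Let $K$ be a bad piece, with guard $Z$. We split both its terminals and its guard, the latter as in the construction of directed tree-decompositions in \cite{JRST}. Apply Lemma \ref{l:sep} twice to $(D,\cc P[K])$:
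\begin{itemize}
\item with $A=Z$, obtaining a set $S'$ (if $Z=\emptyset$, take $S'=\emptyset$);
\item with $A$ consisting of one vertex from each terminal in $\cc P[K]$, obtaining a set $S''$.
\end{itemize}
Let $S_K=S'\cup S''$. The children of $K$ are the components of $D[K\setminus S_K]$.

Consider a child $K'$ which is not shown to be easy by either application. Then $|\cc P[K']|\leq\frac78|\cc P[K]|$, and the component $L$ of $D-S'$ containing $K'$ satisfies $|L\cap Z|\leq\frac78|Z|$. The set $S_K\cup(L\cap Z)$ is a guard of $K'$. Indeed, a strong set which meets $K'$ and avoids this set lies in $L$, so it avoids $Z$, so it lies in $K$, and so it lies in $K'$. This guard has size at most $2s+14s=16s$, as required.

Since bad pieces contain terminals, each vertex lies in at most $h=1+\log_{8/7}n$ bad pieces.

\medskip\noindent\emph{Step 2: arranging the wide parts.}
Let $\cc Q$ be the family of bad pieces with no bad child. These are disjoint strong sets, and they form a $16s$-guarded family. Run the algorithm on $(D,\cc Q)$ with parameters $c_2$ and $16s$. If it reports infeasibility, then $(D,\cc P)$ is not $c$-feasible by Lemma \ref{l:add}, and we stop. Otherwise we obtain a set $X$ hitting $\cc Q$, with a layout of cost at most
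\[
w=F(c_2)+29\cdot16s.
\]
Every bad piece contains a member of $\cc Q$, and so meets $X$.

\medskip\noindent\emph{Step 3: isolating the good pieces.}
Let $C$ be a component of $D-X$, and let
\[
A_C=C\cap\bigcup\{S_K:K\text{ is a bad piece meeting }C\}.
\]

\begin{claim}\label{c:few}
We have $|A_C|\leq2swh$, and every strong subset of $C\setminus A_C$ lies in a good piece.
\end{claim}
\begin{proof}[Proof of claim]
By Lemma \ref{l:lay}(ii), $C$ has a guard of size at most $w$. A bad piece meeting $C$ also meets $X$, and therefore meets this guard. So at most $wh$ bad pieces meet $C$, and each contributes at most $2s$ vertices to $A_C$.

A strong subset of $C\setminus A_C$ lies in a root piece. Whenever it lies in a bad piece $K$, it avoids $S_K$ and so lies in a child of $K$. Hence it lies in a good piece.
\end{proof}

If $A_C\neq\emptyset$, apply Lemma \ref{l:sep} to $(D[C],\cc P[C])$ with $A=A_C$, and delete the resulting separator. Repeat this in each component $C'$ which meets $A_C$ and is not known to be easy, with $A=A_C\cap C'$. After at most $1+\log_{8/7}(2swh)$ rounds, every remaining component is easy or avoids $A_C$. Each round adds at most $s$ to the cost.

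\medskip\noindent\emph{Step 4: finishing.}
By Claim \ref{c:few}, each remaining component is easy or lies in a good piece. Every terminal which has not yet been hit lies in such a component. By Lemma \ref{l:lay}(i), we can hit the terminals in a component at cost at most
\[
\max\{\pi(c,\theta),\,F(c_1)+29\theta\}\leq F(c_1)+29\theta+\pi(c,0).
\]

We combine the layouts from Steps 2, 3 and 4 using Lemma \ref{l:lay}(iii). Put $u=c+1$. Since $\log(2swh)=O(\Lambda+\log\alpha)$, the total cost is at most
\begin{equation}\label{e:cost}
F(c_1)+F(c_2)+29\theta+O\big(u\log(2u)\,(\Lambda+\log\alpha)\big),
\end{equation}
where the implied constant is independent of $\alpha$. The numbers $c_1+1$ and $c_2+1$ sum to $u$, and each is at most $\frac23u$. As $\log\frac32>\frac12$, it follows that
\[
F(c_1)+F(c_2)\leq\alpha\Lambda\,u\log(2u)\big(\log(2u)-\tfrac12\big)=F(c)-\tfrac12\alpha\Lambda\,u\log(2u).
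\]
So for large enough $\alpha$, the quantity (\ref{e:cost}) is at most $F(c)+29\theta$.

It remains to bound the running time. Apart from its recursive calls, each call takes polynomial time. Let $N=|\cc P|$ and $\ell=\lceil\log(c+1)\rceil$. We show by induction on $\ell$ that there are at most $10^\ell N^2$ calls in total, which is clear when $\ell=0$.

The calls made in Step 1 on the pieces of generation $j\geq0$ have disjoint families of terminals, each of size at most $(7/8)^jN$. So the squares of the sizes of all these families sum to at most $\sum_j(7/8)^jN^2=8N^2$. The call in Step 2 has at most $N$ terminals. In all these calls $\ell$ is smaller, and so the total is at most $1+9\cdot10^{\ell-1}N^2\leq10^\ell N^2$. Since $N\leq n$ and $\ell\leq\log n+2$, this is polynomial in $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Run the algorithm of Theorem \ref{t:rec} on the family of all single vertices, with $\theta=1$ and $c=0,1,2,\ldots$, until it returns a layout. This family is $k$-feasible, so this happens for some $c\leq k$. The result is a layout of $V(D)$, that is, a directed path-decomposition, of width less than $F(k)+29$.
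\end{proof}

\begin{proof}[Proof of Theorem \ref{t:graphs}]
By results of Bodlaender \cite{Bo} and Bodlaender and Kloks \cite{BK}, one can find a path-decomposition of width at most $j$, or decide that there is none, in time $2^{O(j^3)}n^{O(1)}$. We do this for every $j\leq(\log n)^{1/3}$, which takes polynomial time. If no decomposition is found, then $\log n<k^3$, and so $\log(k+\log n)=O(\log k)$. In this case we replace each edge by two opposite edges and apply Theorem \ref{t:main}. A directed path-decomposition of the resulting digraph is a path-decomposition of the graph.
\end{proof}

The factor $\log\log n$ in Theorem \ref{t:main} matters only when $k<\log n$, and it arises solely from the number $h$ in Claim \ref{c:few}. We have not been able to remove it for digraphs. It would also be interesting to know whether the ratio $O(\sqrt{\log k})$ of Theorem \ref{t:FHL} can be attained for path-width.

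\section{Cycle rank and tree-depth}\label{s:depth}
An \emph{elimination forest} for a set $X\subseteq V(D)$ is a rooted forest with vertex set $X$ such that, for every strong set $C$ meeting $X$, some vertex of $C\cap X$ is an ancestor of all the others. We call this vertex the \emph{top} of $C$. Every vertex counts as its own ancestor and descendant, and the \emph{height} of the forest is the largest number of ancestors of a vertex.

The least height of an elimination forest for $V(D)$ is one more than the \emph{cycle rank} of $D$. When $D$ arises from a graph by replacing each edge with two opposite edges, this least height is the \emph{tree-depth} of the graph.

\begin{proof}[Proof of Theorem \ref{t:depth}]
We replace layouts by elimination forests, and cost by height. We now call $(D,\cc P)$ $c$-feasible if there is an elimination forest for $V(D)$ in which each terminal $P$ contains a vertex $v_P$ whose set $B_P$ of ancestors satisfies $|B_P\setminus P|\leq c$. This property is again preserved in subfamilies and induced subdigraphs. If the cycle rank is $k$, then the family of single vertices is $k$-feasible.

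The proofs of Lemma \ref{l:sep} and Theorem \ref{t:rec} use layouts and feasibility only through these facts and Lemmas \ref{l:lay}, \ref{l:add} and \ref{l:pipes}. So it suffices to check these three lemmas. The proof of Lemma \ref{l:add} is unchanged.

For Lemma \ref{l:lay}, a path on $X$ is an elimination forest of height $|X|$, and (i) follows by restricting the ancestor relation. Given a component $K$ of $D-X$, let $Z$ be the set of tops of the strong sets which meet both $K$ and $X$. Then $Z$ is a guard of $K$. If $C$ and $C'$ are two such sets, then $C\cup K\cup C'$ is strong, so the top of one of them is an ancestor of the top of the other. Hence $Z$ is a chain in the forest and $|Z|\leq w$, which proves (ii).

A vertex $z\in X$ belongs to $Z$ if and only if it lies in the same component as $K$ after deleting the vertices of $X$ which are not descendants of $z$. So $Z$ can be computed. For (iii), attach the forest for $X_K$ below the deepest vertex of $Z$, or leave it unattached if $Z=\emptyset$.

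For Lemma \ref{l:pipes}, we take as pipes the families of at most one terminal, each of which can be hit at height at most $1$. Fix a forest witnessing feasibility, and let $A$ be given. Let $S$ be the set of vertices whose descendants include more than half of $A$ and at least two of the vertices $v_P$.

The set $S$ is a chain, closed under taking ancestors. If it is non-empty, then $S\subseteq B_P\cap B_{P'}$ for two distinct terminals $P$ and $P'$, and so $|S|\leq2c$. Every component of $D-S$ consists of descendants of its top, which is not in $S$. So a heavy component contains at most one terminal, which proves (i). If $D$ is strongly connected, then the top of $V(D)$ lies in every $B_P$. When $c=0$ it therefore lies in every terminal, so there is at most one terminal, which proves (ii).

The bound for cycle rank now follows as in the proof of Theorem \ref{t:main}. For graphs, Reidl, Rossmanith, S\'anchez Villaamil and Sikdar \cite{RRSS} find an elimination forest of height at most $j$, or decide that there is none, in time $2^{O(j^2)}n$. We run this for all $j\leq\sqrt{\log n}$, and conclude as in the proof of Theorem \ref{t:graphs}.
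\end{proof}

\end{document}
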